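\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\Sph{\mathbb{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Hyperplane Equipartitions and Twisted Polynomial Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A mass on $\R^d$ will mean a probability measure with a density. A collection of $k$ affine hyperplanes equipartitions a mass if each of the $2^k$ orthants it determines has measure $2^{-k}$. Let $\Delta(m,k)$ be the least $d$ such that any $m$ masses on $\R^d$ have a common equipartition by $k$ hyperplanes. Larger values of $d$ then work too, by projection. The ham sandwich theorem gives $\Delta(m,1)=m$. The study of $k\geq2$ goes back to Gr\"unbaum \cite{Gr} and Hadwiger \cite{Ha}; see \cite{BFHZ2} for a survey.

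Determining $\Delta(m,k)$ is the Gr\"unbaum--Hadwiger--Ramos problem. The general bounds are
\begin{equation}\label{classical}
\Big\lceil \frac{2^k-1}{k}\,m\Big\rceil\ \leq\ \Delta(m,k)\ \leq\ m+(2^{k-1}-1)\,2^{\lfloor\log_2m\rfloor}.
\end{equation}
The lower bound is due to Avis \cite{Av} and Ramos \cite{Ra}, and the upper bound to Mani-Levitska, Vre\'cica and \v Zivaljevi\'c \cite{MVZ}. Ramos conjectured that the lower bound is the exact value. This is true when $k=2$ and $m$ is within one of a power of two, and for a few other pairs \cite{BFHZ1,BFHZ2}.

Counterexamples appeared only in 2026. Frick \cite{Fr} found some for $k=2$, using Gaussian measures and a polynomial construction. A preprint of Sober\'on \cite{So}, cited here from memory, treats $(m,k)=(1,4)$ by perturbing a Gaussian. As far as we know, it has remained open whether the conjecture holds for $k=3$, whether it holds for any given $k\geq 5$, and whether it is always correct up to an additive constant depending on $k$. We answer all three questions in the negative. In Section \ref{final} we prove that for \emph{every} $k\geq2$ there is a $c_k>0$ such that
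$$\Delta(m,k)\ \geq\ \frac{2^k-1}{k}\,m+c_k\log m$$
for all $m$ outside a set of density zero. For $k=2$ we also show that $\log m$ is the correct order of the error.

Our starting point is an idea of Dom\'inguez and Lam \cite{DL}. They twist the entries of the array that encodes polynomial multiplication. After twisting, terms from different antidiagonals can be merged into one coordinate without creating zero divisors, and the dimension of the range drops by one. In Sections \ref{twist} and \ref{system} we use real sign twists to obtain such a drop at many binary places of $m$ at once. The resulting equations are not symmetric in the $k$ hyperplanes and do not come from masses. Sections \ref{symm} and \ref{masses} remove these two defects.

\section{Euler classes for the symmetry group $W$ of the cube}\label{prelim}

Fix $k\geq2$ and put $q=2^k-1$. Let $G=\{\pm1\}^k$, and let $W=G\rtimes S_k$ be the group of signed permutations. It acts on $k$-tuples of vectors by changing their signs and their order. The letter $S$ denotes a nonempty subset of $\{1,\dots,k\}$, and $L_S$ is the real character $g\mapsto\prod_{i\in S}g_i$ of $G$. The sum
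$$U=\bigoplus_S L_S$$
is a $q$-dimensional representation of $W$, in which $S_k$ permutes the coordinates. It is the space of functions with mean zero on the vertices of the $k$-cube.

Let $H$ be $G$ or $W$, let $E$ be a real representation of $H$, and let $Y$ be an $H$-space. For a spectrum $R$, write $R^E_H(Y)$ for the reduced $R$-cohomology, in degree zero, of the Thom spectrum of $-E$ over the Borel construction of $Y$. We omit $Y$ when it is a point, and we pull classes back from a point without change of notation. The ring spectra we need are the sphere $\Sph$, its Postnikov truncations $\tau_{\leq y}\Sph$, and $H\Z=\tau_{\leq0}\Sph$. The following standard facts will be used.

\begin{enumerate}
\item There are Euler classes $a_E\in R^E_H$ with $a_{E\oplus E'}=a_Ea_{E'}$. The class $a_E$ vanishes on $Y$ if there is an $H$-map $Y\to E\setminus0$. If two classes vanish respectively on two invariant open sets that cover $Y$, their product vanishes on $Y$.
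\item For a representation $E$ of $W$ there is a transfer $\tr:R^E_G(Y)\to R^E_W(Y)$, natural in $Y$ and $R$. It satisfies Frobenius reciprocity, so its image, taken over all $E$, is a two-sided ideal.
\item If $Y$ is a finite free $H$-complex and $\pi_iR=0$ for all $i\leq\dim Y-\dim E$, then $R^E_H(Y)=0$. This follows from the Atiyah--Hirzebruch spectral sequence.
\item (\cite[Part II, \S4]{CJ}) If $Y$ is a finite free $H$-complex, $\dim Y<2(\dim E-1)$, and $a_E$ vanishes in $\Sph^E_H(Y)$, then there is an $H$-map $Y\to E\setminus0$.
\item (Quillen \cite{Qu}) For each prime $p$, the classes in $H^*(BW;\F_p)$ that restrict to zero on all elementary abelian $p$-subgroups form a nilpotent ideal.
\item (Adams \cite{Ad}) The sum of $2^l$ copies of the Hopf line bundle over $\R P^l$ is stably trivial.
\end{enumerate}

\section{Twisted products and the bilinear maps $\Psi_r$}\label{twist}

Let $u=\sum a_iX^i$ and $v=\sum b_lX^l$ be real polynomials. Their ordinary product is obtained by summing the array $[a_ib_l]$ along its antidiagonals. We twist this array once for each power of two.

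\begin{defi}
For $j\geq0$, write $u=\sum_{0\leq\rho<2^j}X^\rho u_\rho(X^{2^j})$, and decompose $v$ in the same way. The $j$-th twisted product is
$$u\odot_jv=\sum_{0\leq\rho<2^j}u_\rho(T)\,v_\rho(-T)\ \in\ \R[T].$$
\end{defi}

Thus the array is cut into blocks of size $2^j$, each block is replaced by its trace, the signs of alternate columns are changed, and the antidiagonals are summed.

\begin{lemma}\label{parallel}
If $u,v\neq0$ and every $u\odot_jv$ is an even polynomial, then $v$ is a real multiple of $u$.
\end{lemma}

\begin{proof}
We show by induction that $v/u\in\R(X^{2^j})$ for all $j$, which forces $v/u$ to be constant. The case $j=0$ is trivial. Suppose that $v/u=\theta(X^{2^j})$ with $\theta\in\R(T)$. The powers $X^\rho$ with $\rho<2^j$ are a basis of $\R(X)$ over $\R(X^{2^j})$, so $v_\rho=\theta u_\rho$. Hence
$$u\odot_jv=\theta(-T)\,(u\odot_ju).$$
The polynomial $u\odot_ju$ is even. It is nonzero, because it equals $\sum_\rho|u_\rho(T)|^2$ for purely imaginary $T$. So $\theta$ is even, and $v/u\in\R(X^{2^{j+1}})$.
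\end{proof}

Let $\beta_1,\beta_2,\dots$ be a list of the following bilinear forms in $(u,v)$: the form $\sum a_ib_i$, and the coefficients of all odd powers of $T$ in all the products $u\odot_jv$. Only finitely many of them are nonzero on polynomials of bounded degree. We merge them into $r$ coordinates.

\begin{defi}
The bilinear map $\Psi_r:\R[X]\times\R[X]\to\R^r$ is
$$\Psi_r(u,v)=\sum_l\beta_l(u,v)\,(1,l,\dots,l^{r-1}).$$
\end{defi}

For integers $A,B\geq0$, let $\kappa(A,B)$ be the number of binary places at which both have the digit $1$, and put
$$w(A,B)=A+B-\kappa(A,B).$$

\begin{theorem}\label{Psi}
The function $w$ is nondecreasing in each variable. If $u,v\neq0$ and $\Psi_r(u,v)=0$, then $w(\deg u,\deg v)\geq r$.
\end{theorem}

\begin{proof}
Put $D_j=\lfloor A/2^j\rfloor+\lfloor B/2^j\rfloor$. Then $\lceil D_j/2\rceil=D_{j+1}+\delta_j$, where $\delta_j=1$ if at least one of $A,B$ has the digit $1$ at place $j$, and $\delta_j=0$ otherwise. Let $\alpha$ denote the binary digit sum. We have $\sum_{j\geq1}\lfloor A/2^j\rfloor=A-\alpha(A)$ and $\sum_j\delta_j=\alpha(A)+\alpha(B)-\kappa(A,B)$. Therefore
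$$\sum_{j\geq0}\lceil D_j/2\rceil=w(A,B),$$
which proves monotonicity.

Now take $A=\deg u$ and $B=\deg v$. Since $\deg(u\odot_jv)\leq D_j$, at most $w(A,B)+1$ of the numbers $\beta_l(u,v)$ are nonzero. At least one is nonzero by Lemma \ref{parallel}, because $\sum a_ib_i\neq0$ when $u$ and $v$ are proportional. Any $r$ of the vectors $(1,l,\dots,l^{r-1})$ are linearly independent. So $\Psi_r(u,v)=0$ requires $w(A,B)+1>r$.
\end{proof}

\begin{example}
For two quadratics the surviving forms are
$$a_1b_0-a_0b_1,\qquad a_1b_2-a_2b_1,\qquad a_2b_0-a_0b_2,\qquad a_0b_0+a_1b_1+a_2b_2.$$
There are four of them, against five coefficients of the ordinary product. The terms $a_0b_0$ and $a_2b_2$ of degrees $0$ and $4$ now share a coordinate. This is a real counterpart of the way the polynomials $c+\lambda cX^4$ are used in \cite{DL}.
\end{example}

\begin{remark}
For fixed degrees, nonsingular bilinear maps with savings governed by binary digits go back to Milgram \cite{Mi} and Lam \cite{La}. We need a single map that achieves a saving for all pairs of degrees simultaneously.
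\end{remark}

\section{Marked places and a system of $2^k-1$ twisted products}\label{system}

We first single out the binary places of $m$ that will contribute.

\begin{defi}\label{marked}
An integer $t\geq0$ is a \emph{marked place} of $m$ if
$$m=2^{t+2k+1}m'+m'',\qquad m'\equiv1\pmod k,\qquad \tfrac54\,2^t\leq m''<\tfrac74\,2^t.$$
The number of marked places of $m$ is denoted by $\gamma_k(m)$.
\end{defi}

At a marked place $t$ the number $m$ has the digit $1$, and it has the digit $0$ at $t+1,\dots,t+2k$. So distinct marked places differ by at least $2k+1$.

\begin{lemma}\label{digits}
Let $t$ be a marked place of $m$. For $1\leq i\leq2^{k-1}$ let $A_i,B_i\geq0$ be integers with
$$|A_i+B_i-m|\leq2^{t-2}\quad\text{for all }i,\qquad\Big|\sum_iA_i-\frac{qm}{k}\Big|\leq2^t.$$
Then for some $i$ the numbers $A_i$ and $B_i$ both have the digit $1$ at one of the places $t,\dots,t+2k$.
\end{lemma}

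\begin{proof}
Suppose not, and put $\Lambda=2^{t+2k+1}$. The remainder of $A_i+B_i$ modulo $\Lambda$ lies in $[2^t,2^{t+1})$. So this sum has the digit $1$ at $t$ and the digit $0$ at the next $2k$ places. As $A_i$ and $B_i$ do not both have a $1$ at $t$, there is no carry out of that place. Proceeding upward, we find that both numbers have the digit $0$ at $t+1,\dots,t+2k$. Consequently
$$\sum_iA_i=\Lambda A'+A'',\qquad A'\in\Z,\quad 0\leq A''<2^{t+k}.$$
Both $kA''$ and $qm''$ lie in $[0,k2^{t+k})$. Hence
$$\Lambda\,|kA'-qm'|\leq k2^t+|kA''-qm''|<k2^{t+k+1}\leq\Lambda.$$
Thus $k$ divides $qm'$, and so $k$ divides $2^k-1$. This is impossible: if $p$ is the least prime factor of $k$, then $p$ would be odd and the order of $2$ modulo $p$ would divide $\gcd(k,p-1)=1$.
\end{proof}

Identify $\R^{n+1}$ with the polynomials of degree at most $n$, and let $S^n$ be its unit sphere.

\begin{theorem}\label{small}
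Let $n,r\geq1$ and $s=kn-qr$. Suppose that $r\leq m\leq r+s$, and that $m$ has at least $g$ marked places $t$ with $2^t\geq2^ks$. Then there is a compact $G$-invariant semialgebraic set $Z\subset(S^n)^k$ such that
\begin{enumerate}
\item[(a)] $\dim Z\leq s-g$;
\item[(b)] for every neighborhood $O$ of $Z$ there is a $G$-map $(S^n)^k\to U^r$ with all its zeros in $O$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose distinct real numbers $p_S$. Put $S'=S\setminus\{\min S\}$. For an array $b=(b_{S,i})_{i\in S}$ of nonnegative integers, put $A_S=b_{S,\min S}$ and $B_S=\sum_{i\in S'}b_{S,i}$. Call $b$ admissible if
$$w(A_S,B_S)\geq r\ \text{ for all }S,\qquad\sum_{S\ni i}b_{S,i}\leq n\ \text{ for all }i.$$
Let $Z$ be the union, over all admissible $b$, of the sets
$$Z_b=\{(u_1,\dots,u_k)\in(S^n)^k:\ \ord_{p_S}u_i\geq b_{S,i}\text{ whenever }i\in S\},$$
where $\ord_p$ is the order of vanishing at $p$.

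To prove (a), note that $Z_b$ is a product of spheres, with
\begin{equation}\label{dimZ}
\dim Z_b=kn-\sum_S(A_S+B_S)\leq s-\sum_S\kappa(A_S,B_S).
\end{equation}
Each $A_S+B_S$ is at least $r$, and their total is at most $kn=qr+s$. So each lies in $[r,r+s]$, and $|A_S+B_S-m|\leq s$.

For the $2^{k-1}$ sets $S$ containing $1$ we have $A_S=b_{S,1}$. The entries of $b$ with $i\neq1$ add up to at most $(k-1)n$, while all the entries add up to at least $kn-s$. Hence $n-s\leq\sum_{S\ni1}A_S\leq n$. Also $|kn-qm|=|s-q(m-r)|\leq qs$. It follows that
$$\Big|\sum_{S\ni1}A_S-\frac{qm}{k}\Big|\leq2^ks.$$
Lemma \ref{digits} therefore applies at each of the $g$ marked places. The intervals $[t,t+2k]$ are disjoint, so $\sum_S\kappa(A_S,B_S)\geq g$. Now (a) follows from \eqref{dimZ}.

To prove (b), define $\Phi^\varepsilon:(S^n)^k\to U^r$ for $\varepsilon>0$ by
$$\Phi^\varepsilon_S(u)=\Psi_r\Big(u_{\min S}(p_S+\varepsilon X),\ \prod_{i\in S'}u_i(p_S+\varepsilon X)\Big),$$
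an empty product being $1$. This component is linear in each $u_i$ with $i\in S$ and independent of the others, so $\Phi^\varepsilon$ is a $G$-map. By compactness it suffices to show that $u\in Z$ whenever $u^\nu\to u$, $\varepsilon_\nu\to0$ and $\Phi^{\varepsilon_\nu}(u^\nu)=0$.

Let $f^\nu\to f\neq0$ be polynomials of bounded degree. In $f^\nu(p+\varepsilon_\nu X)$, each coefficient of degree greater than $\ord_pf$ is negligible compared with the coefficient of degree $\ord_pf$. So a subsequence converges, after normalization, to a nonzero polynomial of degree at most $\ord_pf$.

Apply this to both arguments of $\Psi_r$, and put $b_{S,i}=\ord_{p_S}u_i$. For each $S$ we obtain two nonzero polynomials, of degrees at most $A_S$ and $B_S$, on which $\Psi_r$ vanishes. Theorem \ref{Psi} gives $w(A_S,B_S)\geq r$. Since $u_i$ has at most $n$ roots, $b$ is admissible, and $u\in Z_b$.
\end{proof}

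\begin{remark}
Ordinary multiplication would give only $\dim Z\leq s$. The further drop by $g$ is the source of our entire improvement on \eqref{classical}.
\end{remark}

\section{Passing from sign changes to signed permutations}\label{symm}

The maps $\Phi^\varepsilon$ do not commute with $S_k$. We get around this by showing that a power of $a_U$ is a transfer from $G$. Arguments of this kind, which reduce to elementary abelian subgroups, are familiar from Carlson \cite{Ca} and Mathew--Naumann--Noel \cite{MNN}.

Let $e\in H^{2q}(BW;\Z)$ be the top Chern class of $U\otimes\C$. Put $x_i=c_1(L_{\{i\}}\otimes\C)$ and
$$\xi=x_1x_2^2x_3^4\cdots x_k^{2^{k-1}}\in H^{2q}(BG;\Z).$$

\begin{lemma}\label{nil}
There is an integer $J\geq1$, depending only on $k$, such that $(e^\lambda-\tr\xi^\lambda)^J=0$ whenever $\lambda$ is a power of two.
\end{lemma}

\begin{proof}
Put $z=e^\lambda-\tr\xi^\lambda$. We claim that $z$ restricts to zero modulo $p$ on every nontrivial elementary abelian $p$-subgroup $A$ of $W$. There are two cases.

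Case 1: $A\subset G$. Then $p=2$. Moore's determinant identity gives, in $H^*(BG;\F_2)$,
$$e=\prod_S\sum_{i\in S}x_i=\det\big(x_i^{2^{j-1}}\big)=\sum_{\sigma\in S_k}\sigma(\xi).$$
Raising this to the power $\lambda$ yields $e^\lambda=\sum_\sigma\sigma(\xi^\lambda)$. By the double coset formula, the right side is the restriction of $\tr\xi^\lambda$ to $G$.

Case 2: $A\not\subset G$. The restriction of $\tr\xi^\lambda$ to $A$ is a sum of transfers from the proper subgroup $A\cap G$. Such transfers vanish modulo $p$, because restriction from $A$ to $A\cap G$ is surjective and the index is divisible by $p$.

It remains to see that $e$ vanishes on $A$. Suppose that $A$ were transitive on the vertices of the cube. Being abelian and faithful, it would act freely on them, so $|A|=2^k$. It would then be the full group of diagonal sign changes in some orthonormal basis of $\R^k$, and hence be generated by reflections. A reflection in $W$ either lies in $G$ or interchanges two coordinates up to sign, and in the latter case it fixes a vertex. This gives $A\subset G$, a contradiction. So $A$ is not transitive and fixes a nonzero vector of $U$. Thus $e$ vanishes on $A$, and the claim is proved.

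By fact 5, some power $z^{J_0}$, with $J_0$ independent of $\lambda$, is divisible by each prime factor of $|W|$. A further fixed power is divisible by $|W|$. It is zero, since $|W|$ annihilates the cohomology of $BW$ in positive degrees.
\end{proof}

\begin{lemma}\label{transfer}
Let $y\geq1$, $R=\tau_{\leq y}\Sph$ and $N=2^{y+1}(y+1)J$. Then $a_U^N=\tr c$ for some $c\in R^{NU}_G$.
\end{lemma}

\begin{proof}
Put $\lambda=2^y$. By fact 6, the sum of $2\lambda$ Hopf bundles has a Thom class in $R$-cohomology over $\R P^{y+1}$. This class extends over $\R P^\infty$, because $\pi_iR=0$ for $i>y$. Hence each $2\lambda L_S$ is $R$-orientable over $BG$.

The $G$-representation $E=\bigoplus_i2^{i-1}L_{\{i\}}$ has dimension $q$. So the Thom isomorphisms give
$$R^{2\lambda E}_G\cong R^{2\lambda q}(BG)\cong R^{2\lambda U}_G.$$
Let $b\in R^{2\lambda U}_G$ correspond to $a_E^{2\lambda}$. We map to $H\Z$ and use the complex orientation of $2\lambda U$. Then $b$ maps to $\pm\xi^\lambda$, and the sign is irrelevant since $2\xi=0$. Therefore
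$$z=a_U^{2\lambda}-\tr b\in R^{2\lambda U}_W$$
maps to $e^\lambda-\tr\xi^\lambda$.

By Lemma \ref{nil}, $z^J$ maps to zero, so it lifts to the cohomology theory $\tau_{\geq1}R$. The multiplication $(\tau_{\geq1}R)^{\wedge(y+1)}\to R$ is null, since its source has no homotopy below degree $y+1$. Thus $z^{J(y+1)}=0$. Modulo the ideal of transfers, this equation reads $a_U^N=0$.
\end{proof}

Let $V_d$ be the Stiefel manifold of orthonormal $k$-frames in $\R^d$. The group $W$ acts freely on it, and $\dim V_d\leq k(d-1)$.

\begin{theorem}\label{Wmap}
Let $y$ and $N$ be as in Lemma \ref{transfer}, and let $n,r,s,m,g$ be as in Theorem \ref{small}. Suppose that $n+1\geq k$, and that
$$s\leq qN+y,\qquad g>y,\qquad y<q(r+N)-2.$$
Then there is a $W$-map $V_{n+1}\to U^{r+N}\setminus0$.
\end{theorem}

\begin{proof}
Take $R=\tau_{\leq y}\Sph$, and take $c$ from Lemma \ref{transfer}. The set $Z$ of Theorem \ref{small} is a finite free $G$-complex with $\dim Z\leq s-g<qN$. By fact 3, $c$ vanishes on $Z$. Triangulating the pair $((\R P^n)^k,Z/G)$ gives an invariant open neighborhood $O$ that retracts equivariantly onto $Z$. Then $c$ vanishes on $O$ as well.

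Choose a $G$-map $(S^n)^k\to U^r$ with all its zeros in $O$. The class $a_U^r$ vanishes on the complement of the zero set. By fact 1, $c\,a_U^r=0$ on $(S^n)^k$. By fact 2,
$$a_U^{N+r}=\tr(c)\,a_U^r=\tr(c\,a_U^r)=0\quad\text{in }R_W^{(r+N)U}\big((S^n)^k\big).$$
Restrict this to $V_{n+1}$, which has dimension at most $kn=qr+s\leq q(r+N)+y$. Fact 3, applied to $\tau_{\geq y+1}\Sph$, shows that
$$\Sph_W^{(r+N)U}(V_{n+1})\longrightarrow R_W^{(r+N)U}(V_{n+1})$$
is injective. So the stable cohomotopy Euler class vanishes. The last hypothesis puts us in the range of fact 4, which provides the map.
\end{proof}

\section{Realization of equivariant maps by masses}\label{masses}

For $u\in V_d$, let $E_u$ be the span of $u_1,\dots,u_k$, and put $\chi_S(u;x)=\prod_{i\in S}\sgn\langle u_i,x\rangle$. Each $h\in L^1(\R^d)$ defines a $W$-map
$$F_h:V_d\to U,\qquad F_h(u)_S=\int h(x)\,\chi_S(u;x)\,dx.$$
Its coordinates are bounded by $\|h\|_1$. If $h$ is a probability density, then $F_h(u)=0$ exactly when the hyperplanes $u_i^\perp$ equipartition it. If $h$ is $C^1$ with compact support, then $F_h$ is $C^1$, as one sees by rotating $h$ instead of $u$.

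These maps are far from dense among all $W$-maps, but they become dense on suitably small subsets.

\begin{defi}
A compact invariant set $Y\subset V_d$ is \emph{scattered} if $E_u\cap E_{u'}=0$ whenever $u,u'\in Y$ lie in different $W$-orbits.
\end{defi}

\begin{lemma}\label{approx}
If $Y$ is scattered, every $W$-map $f:Y\to U$ is a uniform limit of maps $F_h|_Y$ with $h\in C_c^\infty(\R^d)$.
\end{lemma}

\begin{proof}
Fix $1\leq l\leq k$. We shall find a Schwartz function $h$ such that, on $Y$, the coordinates of $F_h$ with $|S|<l$ vanish and those with $|S|=l$ are as close as we wish to those of $f$. This suffices: apply it for $l=1,\dots,k$ in turn, each time subtracting $F_h$ from $f$, and then approximate the sum of the resulting functions in $L^1$.

Consider the closed cones
$$K_l=\Big\{\sum_{i\in S}t_iu_i:\ u\in Y,\ |S|=l,\ t\in\R^S\Big\},\qquad K_0=\{0\}.$$
Choose an odd continuous function $\omega$, supported in $\{1\leq|t|\leq2\}$, with $\int\omega(t)\,dt/t=\pi$. Define $\psi$ on $K_l$ by
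$$\psi\Big(\sum_{i\in S}t_iu_i\Big)=f_S(u)\prod_{i\in S}\omega(t_i).$$
Since $Y$ is scattered, a nonzero point of $K_l$ determines $u$ up to $W$. As $f$ is equivariant and $\omega$ is odd, $\psi$ is well defined. It is continuous, because the parametrization of $K_l$ is proper and hence a quotient map. Its support is compact and disjoint from $K_{l-1}$.

Fix a compact neighborhood $Q$ of this support in $\R^d$, disjoint from $K_{l-1}$. By Tietze's theorem and smoothing, $\psi$ can be approximated uniformly on $K_l$ by smooth functions $\tilde\psi$ supported in $Q$. Put
$$h(x)=\mathrm{i}^{-l}\int\tilde\psi(\eta)\,e^{2\pi\mathrm{i}\langle\eta,x\rangle}\,d\eta,\qquad \mathrm{i}=\sqrt{-1}.$$
The marginal of $h$ on a linear subspace is the inverse Fourier transform of the restriction of $\mathrm{i}^{-l}\tilde\psi$ to that subspace. So $F_h(u)_S=0$ for $u\in Y$ and $|S|<l$.

Away from $t=0$, the distribution $\int\sgn(x)e^{2\pi\mathrm{i}tx}dx$ equals $\mathrm{i}/(\pi t)$. For $u\in Y$ and $|S|=l$ we therefore get
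$$F_h(u)_S=\pi^{-l}\int_{\R^S}\tilde\psi\Big(\sum_{i\in S}t_iu_i\Big)\prod_{i\in S}\frac{dt_i}{t_i}.$$
On $Q$ the $|t_i|$ are bounded above and away from zero, uniformly in $u$. So as $\tilde\psi\to\psi$, the right side converges uniformly to $f_S(u)$. Finally, replace $h$ by its real part.
\end{proof}

We next impose the inequalities
\begin{equation}\label{range}
\begin{aligned}
(2k-1)d+2k&<2q\,(m-2),\\
(2k-l)d&<(2q+1-2^l)(m-2)\qquad(1\leq l<k).
\end{aligned}
\end{equation}
Since $(2^l-1)/l<q/k$ for $1\leq l<k$, they hold whenever $m$ is large and $d/m$ is close enough to $q/k$. Let $\mathcal B$ be the Banach space of $C^1$ functions on $\R^d$ that vanish outside the unit ball.

\begin{lemma}\label{generic}
Assume \eqref{range}, and let $f_1,\dots,f_{m-2}:V_d\to U$ be $W$-maps of class $C^1$. For a dense set of $(h_j)\in\mathcal B^{m-2}$, the common zero set of the maps $f_j+F_{h_j}$ is scattered.
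\end{lemma}

\begin{proof}
For a proper subset $I$ of $\{1,\dots,k\}$, let $P_I$ be the semialgebraic set of pairs $(u,u')\in V_d\times V_d$ such that
$$E_u\cap E_{u'}\neq0,\qquad \{i:\ u'_i\in\{\pm u_1,\dots,\pm u_k\}\}=I.$$
We must arrange that no pair in any $P_I$ consists of two common zeros. Put $l=|I|$ and $\rho=2q+1-2^l$.

If $l\geq1$, then $\dim P_I\leq(2k-l)d$, since $l$ of the $2k$ vectors are determined by the others up to finitely many choices. If $l=0$, some nonzero combination of the $u'_i$ lies in $E_u$. The combination and its value depend on fewer than $2k$ parameters and determine one vector, so $\dim P_I\leq(2k-1)d+2k$. In both cases \eqref{range} gives
\begin{equation}\label{count}
\dim P_I<(m-2)\rho.
\end{equation}

For $(u,u')\in P_I$, consider the $q$ functions $\chi_S(u;\cdot)$ together with the $2^k-2^l$ functions $\chi_S(u';\cdot)$ for which $S\not\subset I$. These $\rho$ functions are linearly independent on the unit ball. Indeed, take a relation among them and an index $i\notin I$. The hyperplane $(u'_i)^\perp$ differs from every $u_j^\perp$. The jump of the relation across it is thus a combination of the functions $\chi_{S\setminus\{i\}}(u';\cdot)$ with $i\in S$, where $\chi_\emptyset=1$. These are independent on that hyperplane. So no $\chi_S(u';\cdot)$ occurs in the relation, and the $\chi_S(u;\cdot)$ are independent.

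Hence we can choose $h^1,\dots,h^\rho\in\mathcal B$ for which the corresponding $\rho$ coordinates of $(F_{h^a}(u),F_{h^a}(u'))$, $1\leq a\leq\rho$, form an invertible matrix. The same choice works for nearby pairs. Cover $P_I$ by countably many compact sets $K$, each contained in a smooth submanifold of $P_I$ on which one such choice works.

Fix $K$ and any $(h_j)$, and replace $h_j$ by $h_j+\sum_a\lambda_{ja}h^a$. If $(u,u')\in K$ is a pair of common zeros, we can solve for $(\lambda_{ja})\in\R^{(m-2)\rho}$ as a $C^1$ function of $(u,u')$. By \eqref{count}, the values of this function form a set of measure zero. So the $(h_j)$ that have no pair of common zeros in $K$ form a dense set. This set is open because $K$ is compact. Baire's theorem finishes the proof.
\end{proof}

\begin{theorem}\label{realize}
Assume \eqref{range}. If there is a $W$-map $V_d\to U^{m-1}\setminus0$, then there are $m$ masses on $\R^d$, with smooth positive densities, that have no common equipartition by $k$ hyperplanes.
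\end{theorem}

\begin{proof}
After smoothing and averaging over $W$, we may take the given map $(f_1,\dots,f_{m-1})$ to be $C^1$. We replace its components, one at a time, by maps $F_h$ with $h\in C^1_c(\R^d)$.

To replace $f_j$, first perturb the other $m-2$ components as in Lemma \ref{generic}, so that their common zero set $Y$ is scattered. If the perturbation is small, the whole map still has no zero, so $f_j$ has no zero on $Y$. Components that already had the form $F_h$ keep this form. By Lemma \ref{approx} there is an $h\in C_c^\infty$ such that $F_h$ has no zero on $Y$. Replacing $f_j$ by $F_h$ again gives a map without zeros.

After $m-1$ steps we have functions $h_1,\dots,h_{m-1}$ for which the $F_{h_j}$ have no common zero. A small change makes them smooth. Since $F_h=0$ for radial $h$, we may also subtract radial bump functions to arrange that $\int h_j=0$.

Let $\varphi$ be the standard Gaussian density. For small $\varepsilon>0$,
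$$\varphi,\quad\varphi+\varepsilon h_1,\quad\dots,\quad\varphi+\varepsilon h_{m-1}$$
are positive probability densities. Suppose that $k$ hyperplanes equipartition them all. Each hyperplane bisects $\varphi$, so it passes through the origin. Any two of them cut $\varphi$ into quarters, so they are orthogonal. Their unit normals therefore form a point $u\in V_d$, and $F_{h_j}(u)=0$ for every $j$. This is a contradiction.
\end{proof}

\section{The lower bound for $\Delta(m,k)$ and the conjecture of Ramos}\label{final}

We can now show that each marked place of $m$ forces a definite increase in $\Delta(m,k)$.

\begin{theorem}\label{main}
For every $k\geq2$ there is a constant $C_k$ such that, for all $m\geq1$,
$$\Delta(m,k)\ \geq\ \frac{2^k-1}{k}\,m+\frac{\gamma_k(m)}{2k}-C_k.$$
\end{theorem}

\begin{proof}
Write $\gamma=\gamma_k(m)$. All implied constants depend only on $k$. By \eqref{classical}, we may assume that $\gamma$ exceeds any prescribed constant of this kind. Put
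$$y=\lfloor\gamma/2\rfloor,\qquad N=2^{y+1}(y+1)J,\qquad r=m-1-N,$$
$$n=\Big\lfloor\frac{q(m-1)+y}{k}\Big\rfloor,\qquad s=kn-qr.$$
We check the hypotheses of Theorems \ref{Wmap} and \ref{realize}.

Marked places differ by at least $2k+1\geq5$, so $m\geq2^{5(\gamma-1)}$. On the other hand $N=O(4^y)=O(2^\gamma)$. For large $\gamma$ it follows that $r\geq1$, that $n+1\geq k$, and that $y<q(r+N)-2$.

Next, the definition of $n$ gives
$$qN+y-k<s\leq qN+y.$$
Hence $s\geq N+1$, which means that $r\leq m\leq r+s$. Also $2^ks=O(4^y)$. A marked place $t$ with $2^t<2^ks$ thus satisfies $t\leq2y+O(1)$, and there are at most $2y/5+O(1)$ such places. The number $g$ of remaining marked places satisfies
$$g\geq2y-2y/5-O(1)>y.$$
Theorem \ref{Wmap} now provides a $W$-map $V_{n+1}\to U^{m-1}\setminus0$.

Finally, $y=O(\log m)$, so $(n+1)/m$ is as close to $q/k$ as we wish when $\gamma$ is large. Thus \eqref{range} holds for $d=n+1$. By Theorem \ref{realize},
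$$\Delta(m,k)>n+1>\frac{q(m-1)+y}{k}.$$
Since $y\geq(\gamma-1)/2$, the theorem follows.
\end{proof}

\begin{corollary}\label{almostall}
For every $k\geq2$ there is a $c_k>0$ such that
$$\Delta(m,k)\geq\frac{2^k-1}{k}\,m+c_k\log m$$
for a set of $m$ of natural density one. In particular, for every $k\geq2$, Ramos's conjecture fails for almost all $m$, and its error is unbounded.
\end{corollary}

\begin{proof}
By Definition \ref{marked}, the place $t$ is marked exactly when the fractional part of $m/(k2^{t+2k+1})$ lies in a certain interval of positive length that depends only on $k$. This interval contains a dyadic interval. So there is a fixed binary word such that each of its occurrences in the expansion of $\lfloor m/k\rfloor$, apart from boundedly many at the lowest places, gives a different marked place of $m$.

Cut the binary expansion of a uniformly random integer in $[0,2^\nu)$ into disjoint blocks of the length of this word. The blocks are independent and uniformly distributed. By the law of large numbers, the word occupies at least a fixed positive fraction of them, with probability tending to one as $\nu\to\infty$. Hence $\gamma_k(m)\geq c\log m$ on a set of density one, for some $c>0$ depending on $k$. Now apply Theorem \ref{main}.
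\end{proof}

Explicit values of $m$ are easy to give. Let $L=3k+4$, let $b$ be the least multiple of $k$ that is at least $2^{3k+3}+5\cdot2^k$, and put
$$m=b\,(1+2^L+\dots+2^{(g-1)L}).$$
The places $iL+k+2$ with $0\leq i<g$ are marked, and $m<2^{gL}$. Along this sequence $\Delta(m,k)$ therefore exceeds $qm/k$ by at least $(\log_2m)/(2kL)-C_k$. The first few cases are as follows.
\begin{equation}
\begin{tabular}{|c|c|c|c|c|}
\hline
$k$ & 2 & 3 & 4 & 5\\
\hline
$q/k$ & $3/2$ & $7/3$ & $15/4$ & $31/5$\\
\hline
$b$ & 532 & 4137 & 32848 & 262305\\
\hline
$L$ & 10 & 13 & 16 & 19\\
\hline
\end{tabular}
\end{equation}

For two hyperplanes, the order of growth in Corollary \ref{almostall} cannot be improved. This is a short consequence of a theorem of Davis \cite{Da}: the space $\R P^{2(l+\alpha(l)-1)}$ does not immerse in $\R^{4l-2\alpha(l)}$, where $\alpha$ is the binary digit sum.

\begin{proposition}
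For all large $m$ we have $\Delta(m,2)\leq\lceil\frac32m+3\log_2m\rceil$. Consequently $\Delta(m,2)-\frac32m$ lies between two positive multiples of $\log m$ for almost all $m$.
\end{proposition}

\begin{proof}
Put $n=\lceil m/2+3\log_2m\rceil$ and $d=m+n$. For large $m$ we have $n<m-1$. Suppose that some $m$ masses on $\R^d$ have no common equipartition by two hyperplanes.

Parametrize nonzero affine functions on $\R^d$, up to positive scalars, by $S^d$. Integrating the signs of two such functions, and the product of their signs, against the masses gives a $G$-map $S^d\times S^d\to U^m\setminus0$. So the stable cohomotopy Euler class of $mU$ over $\R P^d\times\R P^d$ vanishes.

The submanifold $\R P^n\times\R P^n$ is the transverse zero set of a section of $m(L_{\{1\}}\oplus L_{\{2\}})$. The Euler class above is therefore the push-forward of the Euler class of $mL_{\{1,2\}}$ over $\R P^n\times\R P^n$. By Atiyah duality, this push-forward is the map that the inclusion induces on normal bordism in degree $2n-m$. It is injective, because the inclusion is $n$-connected and $2n-m<n$.

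Fact 4 now gives a map $S^n\times S^n\to S^{m-1}$ that is odd in each variable. Since $n<m-1$, such a map yields an immersion of $\R P^n$ in $\R^{m-1}$, by Adem, Gitler and James \cite{AGJ}.

Take $l=\lceil(m+2\log_2m)/4\rceil$. For large $m$ we have $\alpha(l)\leq\log_2m$. Hence $4l-2\alpha(l)\geq m$ and $2(l+\alpha(l)-1)\leq n$, which contradicts Davis's theorem.
\end{proof}

We have not computed the constants $C_k$. Theorem \ref{main} thus gives no information about small pairs $(m,k)$, such as those treated in \cite{Fr,So}. For $k\geq3$ there is also still a linear gap between our lower bound and the upper bound in \eqref{classical}. Is it true that
$$\Delta(m,k)=\frac{2^k-1}{k}\,m+O_k(\log m)$$
for every $k$? By Corollary \ref{almostall}, no smaller order of error is possible.

\end{document}
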